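\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\title{Sharp stability of the Hessian Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $2\le k<n/2$ and $q=\frac{n(k+1)}{n-2k}$. X.-J. Wang's Hessian Sobolev inequality states that
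\[
\int_{\R^n}u\,\sigma_k(-\nabla^2u)\ge S\|u\|_{L^q}^{k+1}
\]
whenever $-u$ is $k$-convex and vanishes at infinity. We prove that the deficit in this inequality is comparable, from above and from below, to the energy distance between $u$ and the family of extremals. This extends the Bianchi--Egnell theorem to the whole range of $k$. In particular, the deficit controls the $L^q$ distance to the power $k+1$ and a weighted $H^1$ distance to the power $2$. Both powers are optimal.

We also prove the sharp stability of the critical equation $\sigma_k(-\nabla^2u)=u^{q-1}$ for functions whose mass is at most $3/2$ times that of one bubble.

The energy does not agree with its second order Taylor expansion at small energy distance. We replace the expansion by a splitting into low and high frequencies, following Glaudo's treatment of the Minkowski inequality.
\end{abstract}
\maketitle

\section{Introduction}
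\subsection{Background}
Fix integers $2\le k<n/2$. For a symmetric $n\times n$ matrix $A$, let $\sigma_j(A)$ be the $j$-th elementary symmetric function of its eigenvalues, and let $\Gamma_k=\{\sigma_1\ge0,\dots,\sigma_k\ge0\}$. We call $u\in C^{1,1}_{\rm loc}$ \emph{admissible} if $-\nabla^2u\in\Gamma_k$ almost everywhere, and we write $\sigma_k[u]=\sigma_k(-\nabla^2u)$. Let $\A$ be the set of admissible functions on $\R^n$ that tend to $0$ at infinity and have finite \emph{Hessian energy}
\[
E(u)=\int_{\R^n}u\,\sigma_k[u]\,.
\]
Such functions are superharmonic, hence nonnegative. Let $S=S(n,k)$ be the best constant in
\begin{equation}\label{eq:HS}
E(u)\ge S\|u\|_q^{k+1}\quad\text{for all }u\in\A,\qquad q=\frac{n(k+1)}{n-2k}\,.
\end{equation}
Wang \cite{Wa} proved that $S>0$ and that equality holds for the \emph{bubble}\footnote{Wang works with $C^2$ functions. Our arguments recover both facts in the class $\A$.}
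\[
U(x)=c_0(1+|x|^2)^{-\frac{n-2k}{2k}},
\]
where we choose $c_0>0$ so that $\sigma_k[U]=U^{q-1}$. By invariance, equality holds on
\[
\M=\{\alpha U_{\lambda,z}:\ \alpha\ge0,\ \lambda>0,\ z\in\R^n\},\qquad U_{\lambda,z}(x)=\lambda^{n/q}U(\lambda(x-z))\,.
\]

For $k=1$, \eqref{eq:HS} is the Sobolev inequality. In that case Brezis and Lieb \cite{BL85} asked whether the \emph{deficit}
\[
\delta(u)=E(u)-S\|u\|_q^{k+1}
\]
controls the distance from $\M$. The following is known about this question and its relatives.
\begin{itemize}
\item For $k=1$, Bianchi and Egnell \cite{BE} showed that the deficit controls the squared $\dot H^1$ distance from $\M$. The corresponding result for the Euler--Lagrange equation is due to Ciraolo, Figalli and Maggi \cite{CFM} for one bubble. Several bubbles are treated in \cite{FG,DSW}.
\item For the $p$-Sobolev inequality, stability was proved in \cite{CFMP}. The sharp exponent for the gradient distance was found by Figalli and Zhang \cite{FZ}.
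\item The closest fully nonlinear results concern a different functional, the total $\sigma_k$-curvature of a conformal metric. They are due to Frank and Peteranderl \cite{FP} for $k=2$ on the sphere, where a frequency decomposition is also used, and to Peteranderl \cite{Pe} for locally conformally flat manifolds.
\item For $k\ge2$, the inequality \eqref{eq:HS} underlies the variational theory of Hessian equations \cite{CW}, and it has a second proof by potential theory \cite{Ve}. Symmetrization for Hessian integrals \cite{Ts} has a quantitative form \cite{MS}, but that theory is restricted to convex functions.
\end{itemize}
To our knowledge, no estimate of the distance from $\M$ by the deficit has been proved for any $k\ge2$, with any exponent. We answer the question of Brezis and Lieb for all $2\le k<n/2$, in sharp form.

The difficulty is that $E$ is a polynomial of degree $k$ in $\nabla^2u$, and a small deficit does not make $\nabla^2(u-U)$ small. The same difficulty appears in a geometric problem, from which we take our main idea.

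\subsubsection{Glaudo's work on the Minkowski inequality}
In \cite{Gl}, Glaudo expands the total mean curvature of a graph $\phi$ over the sphere, assuming only that $\phi$ is small in $C^1$. The expansion contains the term $\int\nabla^2\phi[\nabla\phi,\nabla\phi]$, which is formally cubic but can be as large as the quadratic part. A one-sided curvature bound controls this term at the price of a fixed fraction of $\int|\nabla\phi|^2$. That price is more than the spectral gap of the sphere can pay.

Glaudo observes that only the high frequencies of $\phi$ contribute to the cubic term, because derivatives can be moved onto the low frequencies. The loss therefore falls where the Poincar\'e inequality is very strong, and it is harmless.

\subsection{Results}
We measure distances by the remainder in the first order expansion of the energy,
\begin{equation}\label{eq:D}
\D(u,v)=E(u)-E(v)-(k+1)\int(u-v)\,\sigma_k[v]\qquad(u,v\in\A)\,.
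\end{equation}
For $k=1$ this is $\|\nabla(u-v)\|_2^2$. In general it is nonnegative and comparable to $\int(u-v)(\sigma_k[u]-\sigma_k[v])$, by Lemma~\ref{lem:energy}.

\begin{theorem}\label{thm:main}
Given $2\le k<n/2$, there is $c=c(n,k)>0$ such that every $u\in\A$ satisfies
\[
c\inf_{V\in\M}\D(u,V)\le E(u)-S\|u\|_q^{k+1}\le\inf_{V\in\M}\D(u,V)\,.
\]
\end{theorem}

Since the estimate is two-sided, it determines the deficit up to a constant factor. To convert it into norms we prove a Sobolev inequality for \emph{differences} of admissible functions (Proposition~\ref{prop:diff}):
\begin{equation}\label{eq:diffintro}
\|u-v\|_q^{k+1}\le C(n,k)\int(u-v)\big(\sigma_k[u]-\sigma_k[v]\big)\qquad\text{for all }u,v\in\A\,.
\end{equation}

\begin{corollary}\label{cor:norms}
There is $c=c(n,k)>0$ such that for every $u\in\A$ there is $V\in\M$ with
\[
E(u)-S\|u\|_q^{k+1}\ge c\,\|u-V\|_q^{k+1}+c\int|\nabla^2V|^{k-1}|\nabla(u-V)|^2\,.
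\]
\end{corollary}

The same method applies to approximate solutions of the Euler--Lagrange equation.

\begin{theorem}\label{thm:crit}
Given $2\le k<n/2$, there is $C=C(n,k)$ with the following property. If $u\in\A$ and $\frac12\int U^q\le\int u^q\le\frac32\int U^q$, then for some $\lambda>0$ and $z\in\R^n$
\[
\|u-U_{\lambda,z}\|_q^{k+1}+\D(u,U_{\lambda,z})\le C\,\big\|\sigma_k[u]-u^{q-1}\big\|_{q/(q-1)}^{\frac{k+1}k}\,.
\]
\end{theorem}

Appendix~\ref{app} shows that the exponents in Corollary~\ref{cor:norms} and Theorem~\ref{thm:crit} are optimal. The constants come from a compactness argument and are not explicit. That argument requires the classification of the $L^q$ solutions of the critical equation (Proposition~\ref{prop:liou}). We prove it in the weak form that we need, and claim no priority for the classification of classical solutions.

\subsection{Outline of the proofs}
We sketch the proof of Theorem~\ref{thm:main}. Suppose that $u=U+\varphi$ is close to $U$ and that $\varphi$ is orthogonal to the tangent space of $\M$. Integration by parts gives the exact formula
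\[
E(u)-E(U)=\sum_{j=0}^{k-1}(k-j)I_j,\qquad I_j=\int T_j[\nabla\varphi,\nabla\varphi]\,,
\]
where $T_j$ is a mixed Newton tensor with $j$ entries $-\nabla^2u$ and $k-1-j$ entries $-\nabla^2U$. Thanks to \eqref{eq:diffintro}, the $L^q$ norm can be expanded to second order. With $\gamma=(q-1)/k$, this gives
\[
\delta(u)\approx\sum_{j=0}^{k-1}(k-j)\Big(I_j-\gamma\int U^{q-2}\varphi^2\Big)\,.
\]
The linearized operator has a spectral gap, so $\gamma\int U^{q-2}\varphi^2\le(1-\theta)I_0$ for some $\theta>0$. If $\nabla^2\varphi$ were small compared with $\nabla^2U$, all the $I_j$ would be close to $I_0$ and the proof would be over. For a general admissible $u$ we only know that $I_j\ge0$. Using just this would require $\theta>\frac{k-1}{k+1}$, which the spectral gap does not provide.

As in \cite{Gl}, we write $\varphi=\varphi_1+\varphi_2$, with $\varphi_1$ in a fixed finite-dimensional space and $\varphi_2$ of high frequency. We use the sign of $T_j$ to discard $\varphi_2$ only. In the remaining terms we move the second derivatives onto $\varphi_1$, and find that \emph{every} $I_j$ is at least $\int T_0[\nabla\varphi_1,\nabla\varphi_1]$, up to a cubic error. This suffices, because $\varphi_2$ hardly contributes to $\int U^{q-2}\varphi^2$.

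It remains to show that a function with small deficit is close to $\M$. Here we use that the solution operator of $\sigma_k[w]^{1/k}=f$ is monotone and subadditive. These two properties replace linearity in the usual arguments for compactness, regularity and symmetry.

\subsection{Structure of the paper}
Section~\ref{sec:not} fixes the notation and lists the results that we quote. Section~\ref{sec:energy} develops the calculus of the Hessian energy and proves \eqref{eq:diffintro}. Section~\ref{sec:comp} contains the compactness argument and Section~\ref{sec:freq} the frequency splitting. The main theorems are proved in Section~\ref{sec:proofs}. We close with an open question and with the examples that show optimality.

\section{Notation and quoted results}\label{sec:not}
We write $a\lesssim b$ if $a\le C(n,k)b$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The symbol $\omega(t)$ stands for a quantity, of either sign, bounded in absolute value by a function of $n,k,t$ that tends to $0$ with $t$. Integrals are over $\R^n$ unless stated otherwise. We set $\jx=(1+|x|^2)^{1/2}$ and
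\[
q'=\frac q{q-1},\qquad\gamma=\frac{q-1}k>1,\qquad r=\frac q\gamma=kq',\qquad\mu=S^{\frac n{2k}}\,.
\]
Then $k<r<n/2$, $\frac1r=\frac1q+\frac2n$ and $(\gamma-1)\frac n2=q$. The \emph{symmetries} are the maps $u\mapsto\lambda^{n/q}u(\lambda(\cdot-z))$. They preserve $E$, $\D$, $\|u\|_q$ and $\|\sigma_k[u]-u^{q-1}\|_{q'}$.

Let $A_u=-\nabla^2u$ and $F[u]=\sigma_k[u]^{1/k}$. Let $\C$ be the cone of nonnegative functions in $C_c^\infty(\R^n)$. For $h\in\R^n$ we put $f_h=\frac12(f(\cdot+h)+f(\cdot-h))$.

We denote by $\sigma_k(A_1,\dots,A_k)$ the polarization of $\sigma_k$, and define the symmetric matrix $T(A_1,\dots,A_{k-1})$ by
\[
\tr\big(T(A_1,\dots,A_{k-1})B\big)=\sigma_k(A_1,\dots,A_{k-1},B)\,.
\]
A superscript $(j)$ means that an entry is repeated $j$ times. Given $u$ and $v$, we set
\begin{equation}\label{eq:Tj}
T_j=T\big(A_u^{(j)},A_v^{(k-1-j)}\big),\qquad\bar T=\sum_{j=0}^{k-1}T_j,\qquad\text{so that}\quad\sigma_k[u]-\sigma_k[v]=\tr(\bar TA_{u-v})\,.
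\end{equation}

We use the following known facts.\footnote{Facts (F2), (F4) and (F5) pass from smooth functions to $C^{1,1}_{\rm loc}$ functions by mollification. Fact (F5) is the local estimate of \cite{La} with the radius sent to infinity.}
\begin{enumerate}
\item[(F1)] (\cite{Ga,CNS}) $\Gamma_k$ is a convex cone containing the positive semidefinite matrices, and its interior is $\Gamma_k\cap\{\sigma_k>0\}$. On $\Gamma_k$, the function $\sigma_k^{1/k}$ is concave (hence superadditive) and the polarization of $\sigma_k$ is nonnegative. In particular $T\ge0$ when its entries lie in $\Gamma_k$. Moreover $T(A^{(k-1)})>0$ for $A$ in the interior of $\Gamma_k$.
\item[(F2)] (\cite{Re}) The field $T=T(A_{v_1},\dots,A_{v_{k-1}})$ is divergence free. Thus $\int\psi\tr(TA_v)=\int T[\nabla\psi,\nabla v]$ for $v,v_i\in C^{1,1}_{\rm loc}$ and compactly supported Lipschitz $\psi$.
\item[(F3)] (\cite{CNS}) If $f$ is smooth and positive on a closed ball, then $F[w]=f$ has a smooth admissible solution vanishing on the boundary.
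\item[(F4)] (\cite{TW}) If $u_m,u$ are admissible and $u_m\to u$ in $L^1_{\rm loc}$, then $\sigma_k[u_m]\to\sigma_k[u]$ as distributions.
\item[(F5)] (\cite{La}) If $u$ is admissible on $\R^n$ and $\inf u=0$, then $u\lesssim W(F[u])$, where
\[
Wf(x)=\int_0^\infty\Big(\fint_{B_\rho(x)}f^k\Big)^{1/k}\rho\,d\rho\,.
\]
\end{enumerate}

We also need the mapping properties of the subadditive operator $W$. Let $k<s<n/2$ and $\frac1t=\frac1s-\frac2n$, and put
\[
[f]_s=\sup_{x,\rho}\rho^{n/s}\Big(\fint_{B_\rho(x)}f^k\Big)^{1/k}\le C_s\|f\|_s\,.
\]
Splitting the integral at the optimal radius, as in \cite{He}, gives $Wf\le C_sM(f^k)^{\frac s{kt}}[f]_s^{1-\frac st}$, where $M$ is the maximal operator. The maximal theorem then yields
\begin{equation}\label{eq:W}
\|Wf\|_t\le C_s\|f\|_s^{s/t}[f]_s^{1-s/t}\le C_s'\|f\|_s\,.
\end{equation}
Splitting at $\rho=1$ and using H\"older's inequality gives
\begin{equation}\label{eq:Winf}
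\|Wf\|_\infty\le C_p(\|f\|_p+\|f\|_r)\qquad\text{for }p>n/2\,.
\end{equation}

\section{Computing with the Hessian energy}\label{sec:energy}
We start with the bubble. Let $\tau=n(k-1)/k$.

\begin{lemma}\label{lem:bubble}
The matrix $A_U$ lies in the interior of $\Gamma_k$ at every point, and $U\in\A$. Moreover
\[
|\nabla^2U|\asymp\jx^{-n/k},\qquad T(A_U^{(k-1)})\asymp\jx^{-\tau}\,\mathrm{Id},\qquad U^{q-2}\asymp\jx^{-\tau-4}\,.
\]
\end{lemma}
\begin{proof}
Let $a=c_0\frac{n-2k}k\jx^{-n/k}$ and $t=|x|^2/\jx^2$. The tangential eigenvalues of $A_U$ equal $a$, and the radial one is $a(1-nt/k)$. Hence $\sigma_j(A_U)=\binom nja^j(1-jt/k)>0$ for $j\le k$. For $j=k$ this is a multiple of $\jx^{-n-2}$, as is $U^{q-1}$.

The radial eigenvalue of $T(A_U^{(k-1)})$ is $\frac1k\binom{n-1}{k-1}a^{k-1}$. The tangential ones are obtained by multiplying it by $1-\frac{n(k-1)}{k(n-1)}t$, and $\frac{n(k-1)}{k(n-1)}<1$. The remaining claims follow from the formula for $U$.
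\end{proof}

If $u,v$ are admissible and $\psi=(u-v-s)^+$ has compact support, then (F1), (F2) and \eqref{eq:Tj} give
\begin{equation}\label{eq:mono}
\int\psi\,(\sigma_k[u]-\sigma_k[v])=\int\bar T[\nabla\psi,\nabla\psi]\ge0\,.
\end{equation}
This implies the \emph{comparison principle}: let $u,v$ be admissible in an open set $\Omega$ and continuous on $\overline\Omega$, with $F[u]\le F[v]$ in $\Omega$. If $u\le v$ on $\partial\Omega$, and $\limsup(u-v)\le0$ at infinity when $\Omega$ is unbounded, then $u\le v$. Indeed, $F[v+\eps U]>F[u]$, so \eqref{eq:mono} applied in $\Omega$ forces $(u-v-\eps U-\eps)^+=0$.

The next lemma is modelled on the calculus of pluricomplex energies \cite{Ce,BBGZ}.

\begin{lemma}\label{lem:energy}
The set $\A$ is a convex cone, and $C_c^\infty\subset\A-\A$. For $u_0,\dots,u_k\in\A-\A$, the integrals
\begin{equation}\label{eq:mixed}
E(u_0,\dots,u_k):=\int u_0\,\sigma_k(A_{u_1},\dots,A_{u_k})=\int T(A_{u_2},\dots,A_{u_k})[\nabla u_0,\nabla u_1]
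\end{equation}
converge absolutely, agree, and are symmetric in $u_0,\dots,u_k$. For $u,v\in\A$, let $I_j=\int T_j[\nabla(u-v),\nabla(u-v)]\ge0$. Then
\begin{equation}\label{eq:ID}
I(u,v):=\int(u-v)(\sigma_k[u]-\sigma_k[v])=\sum_{j=0}^{k-1}I_j,\qquad\D(u,v)=\sum_{j=0}^{k-1}(k-j)I_j\,.
\end{equation}
In particular $0\le I\le\D\le kI$.
\end{lemma}
\begin{proof}
Let $u,v\in\A$ and $w=(u+v)/2$. Applying \eqref{eq:mono} to $2u$ and $w$, and letting $s\downarrow0$, we get $\int(2u-w)^+\sigma_k[w]\le E(2u)$. The same holds with $v$ in place of $u$. Since $w\le(2u-w)^++(2v-w)^+$, it follows that $E(w)<\infty$. So $\A$ is a convex cone. If $\zeta\in C_c^\infty$, then $LU+\zeta\in\A$ for large $L$, by Lemma~\ref{lem:bubble}.

By multilinearity it suffices to prove \eqref{eq:mixed} for $u_i\in\A$. The first integral is nonnegative and at most $E(u_0+\dots+u_k)<\infty$. Apply (F2) with $\psi=(u_0-s)^+$ and $v=u_1$, and let $s\downarrow0$. When $u_1=u_0$, monotone convergence gives \eqref{eq:mixed}. The general case then follows from the Cauchy--Schwarz inequality and dominated convergence. The two expressions together give the full symmetry.

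Finally, let $e_j=E(u^{(j)},v^{(k+1-j)})$. Then $I_j=e_{j+2}-2e_{j+1}+e_j$. Also $I=e_{k+1}-e_k-e_1+e_0$ and $\D=e_{k+1}-(k+1)e_1+ke_0$. Summing gives \eqref{eq:ID}.
\end{proof}

We now construct the solution operator.

\begin{lemma}\label{lem:G}
For $f\in\C$ there is a unique $\G f\in\A$ with $F[\G f]=f$. The map $\G$ extends to a Lipschitz map from $L^r_+$ to $L^q_+$ with the following properties.
\begin{enumerate}
\item[(i)] $\G$ is monotone, subadditive and positively homogeneous, so that $|\G f-\G g|\le\G|f-g|$. It commutes with isometries, and $\G(f(\lambda\cdot))=\lambda^{-2}(\G f)(\lambda\cdot)$.
\item[(ii)] $\G f\lesssim Wf$.
\item[(iii)] Let $H$ be an open half-space, and let a bar denote composition with the reflection in $\partial H$. Then $\G f-\overline{\G f}\le\G\big((f-\bar f)^+\one_H\big)$ in $H$.
\end{enumerate}
Furthermore $S>0$, and
\begin{equation}\label{eq:Gnorm}
\|\G f\|_q\le S^{-1/k}\|f\|_r\quad(f\in L^r_+),\qquad E(\G f)\le S^{-1/k}\|f\|_r^{k+1}\quad(f\in\C)\,.
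\end{equation}
\end{lemma}
\begin{proof}
Let $f\in\C$. By (F3), let $w_m$ solve $F[w_m]=f+m^{-3}$ in $B_m$ with zero boundary values. Choose a multiple $b$ of $U$ so large that $F[b]\ge f$ and $|h|^2F[b]\ge|f-f_h|$ for all $|h|\le1$. By comparison,
\[
0\le w_m\le b+m^{-3}(m^2-|x|^2)\,.
\]
Concavity gives $F[(w_m)_h+|h|^2b]\ge F[w_m]$ in $B_{m-1}$. Comparing again,
\[
w_m\le(w_m)_h+|h|^2b+\max_{\partial B_{m-1}}w_m\quad\text{in }B_{m-1}\,,
\]
and the last term tends to $0$.

The $w_m$ are superharmonic and uniformly bounded, so a subsequence converges in $L^1_{\rm loc}$ to some $w$. It satisfies $0\le w\le b$ and $w-w_h\le|h|^2b$. Thus $\nabla^2w$ is bounded below in the sense of distributions. Since $\Delta w\le0$, we get $w\in C^{1,1}$. The function $w$ is admissible because $\Gamma_k$ is closed and convex, and $F[w]=f$ by (F4). Hence $w\in\A$.

On $\C$, uniqueness and (i) (apart from the estimate with $|f-g|$) follow from the comparison principle and the superadditivity of $F$. Property (ii) is (F5). If $f,g,g'\in\C$ and $g'\ge|f-g|$, then $|\G f-\G g|\le\G g'$. So $\|\G f-\G g\|_q\lesssim\|f-g\|_r$ by \eqref{eq:W}. Therefore $\G$ extends to $L^r_+$, and (i) and (ii) hold by density.

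For (iii), let $f,g\in\C$ with $g\ge(f-\bar f)^+\one_H$. The comparison principle in $H$ gives $\G f\le\overline{\G f}+\G g$ there. We conclude by approximation.

For $f\in\C$ we have $E(\G f)\le\|\G f\|_q\|f\|_r^k\lesssim\|f\|_r^{k+1}$. If $u\in\A$, the inequality $\D(u,\G f)\ge0$ gives
\[
(k+1)\int uf^k\le E(u)+C\|f\|_r^{k+1}\,.
\]
Optimizing over $f$, we find $\|u\|_q^{k+1}\lesssim E(u)$, that is, $S>0$. (This duality is the one used in \cite{Ve}.) Finally, $S\|\G f\|_q^{k+1}\le E(\G f)\le\|\G f\|_q\|f\|_r^k$ yields \eqref{eq:Gnorm}.
\end{proof}

The difference of two admissible functions need not be admissible, so \eqref{eq:HS} does not apply to it. The next proposition fills this gap. Comparing $u$ with $v+w$ for an auxiliary $w$ is a device familiar from Ko\l odziej's work \cite{Ko}.

\begin{proposition}\label{prop:diff}
For all $u,v\in\A$ we have $\|u-v\|_q^{k+1}\lesssim I(u,v)$. Consequently,
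\begin{equation}\label{eq:uG}
\|u-\G f\|_q^k\lesssim\|\sigma_k[u]-f^k\|_{q'}\qquad\text{for }u\in\A,\ f\in L^r_+\,.
\end{equation}
\end{proposition}
\begin{proof}
Let $\varphi=u-v$, $w\in\A$ and $s>0$, and put $\psi=(\varphi-w-s)^+$. Write $(\chi_1,\chi_2)=\int\bar T[\nabla\chi_1,\nabla\chi_2]$, with $\bar T$ built from $u$ and $v$. Then $(\varphi,\varphi)=I(u,v)$. By (F2) and (F1),
\[
(\psi,\varphi)-(\psi,\psi)=(\psi,w)=\int\psi\tr(\bar TA_w)\ge0\,.
\]
Hence $(\psi,\varphi)^2\le(\psi,\psi)(\varphi,\varphi)\le(\psi,\varphi)I(u,v)$, and so $(\psi,\varphi)\le I(u,v)$.

Next apply \eqref{eq:mono} to $u$ and $v+w$. Since $\sigma_k[v+w]\ge\sigma_k[v]+\sigma_k[w]$, we obtain
\[
\int\psi\,\sigma_k[w]\le\int\psi\,(\sigma_k[u]-\sigma_k[v])=(\psi,\varphi)\le I(u,v)\,.
\]
Letting $s\downarrow0$ gives $\int\varphi^+\sigma_k[w]\le I(u,v)+E(w)$.

Now take $w=\G f$ with $f\in\C$. By \eqref{eq:Gnorm} and density,
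\[
t^k\|\varphi^+\|_q\le I(u,v)+S^{-1/k}t^{k+1}\qquad\text{for all }t>0\,.
\]
The choice $t=\frac12S^{1/k}\|\varphi^+\|_q$ gives $\|\varphi^+\|_q^{k+1}\lesssim I(u,v)$. Exchanging $u$ and $v$ bounds $\varphi^-$.

For $f\in\C$, \eqref{eq:uG} follows by taking $v=\G f$ and using H\"older's inequality. The general case follows by density.
\end{proof}

\section{Compactness}\label{sec:comp}
In the next proof we use regularity lifting and the integral form of the moving plane method, in the spirit of \cite{CLO}. The operator $\G$ plays the role of the Riesz potential.

\begin{proposition}\label{prop:liou}
If $u\in L^q_+$ is not zero and $u=\G(u^\gamma)$, then $u=U_{\lambda,z}$ for some $\lambda$ and $z$.
\end{proposition}
\begin{proof}
Let $P=u^{\gamma-1}$, so that $P^{n/2}=u^q$ is integrable. Constants in this proof may depend on $u$.

\emph{Step 1: $u$ is bounded.}
Fix $t>\max\{q,\gamma n/2\}$. For $L>0$ put $Kg=\G(P\one_{\{u>L\}}g)$. By Lemma~\ref{lem:G}(ii), \eqref{eq:W} and H\"older's inequality, we can choose $L$ so large that $\|Kg\|_p\le\frac12\|g\|_p$ for $p=q$ and for $p=t$.

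The function $g_0=\G(u^\gamma\one_{\{u\le L\}})$ belongs to $L^q\cap L^t$, and $u\le Ku+g_0$. Since $K$ is monotone and subadditive,
\[
u\le K^mu+\sum_{i<m}K^ig_0\,.
\]
The first term tends to $0$ in $L^q$, and the sum stays bounded in $L^t$. So $u\in L^t$, and \eqref{eq:Winf} gives $u\in L^\infty$.

\emph{Step 2: $u\in C^{1,1}$.}
Let $|h|\le1$ and $\phi=(u-u_h)^+$. By convexity, $u^\gamma\le(u^\gamma)_h+\gamma P\phi$. By Lemma~\ref{lem:G}(i), $\G((u^\gamma)_h)\le u_h$. Therefore
\begin{equation}\label{eq:phi}
\phi\le\gamma\,\G(P\phi)\,.
\end{equation}
For $p>\max\{q,n/2\}$, \eqref{eq:Winf} gives
\[
\|\phi\|_\infty\le C\|\phi\|_q^{q/p}\|\phi\|_\infty^{1-q/p}+C\|\phi\|_q\,,
\]
so $\|\phi\|_\infty\le C\|\phi\|_q$. Choose a ball $B$, independent of $h$, outside which $P$ has small $L^{n/2}$ norm. Then \eqref{eq:phi} and \eqref{eq:Gnorm} give $\|\phi\|_q\le\frac12\|\phi\|_q+C\|\phi\|_{L^r(B)}$. Interpolating $L^r(B)$ between $L^1$ and $L^\infty$, we conclude that
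\[
\|\phi\|_\infty\le C\|\phi\|_{L^1(B)}\,.
\]

Now $u$ is the $L^q$ limit of functions $w_m=\G f_m$, with $f_m\in\C$ and $f_m\to u^\gamma$ in $L^r$. Since $k\ge2$, we have $|A|^2=\sigma_1^2-2\sigma_2\le\sigma_1^2$ on $\Gamma_k$. Thus $|\nabla^2w_m|\le-\Delta w_m$. Testing against a cutoff function shows that $\nabla^2w_m$ is bounded in $L^1_{\rm loc}$. Hence $\|u-u_h\|_{L^1(B)}\le C|h|^2$, and therefore $u-u_h\le C|h|^2$ almost everywhere.

As in Lemma~\ref{lem:G}, it follows that $u\in C^{1,1}$, that $u$ is admissible, and that $\sigma_k[u]=u^{q-1}$. Being uniformly continuous and in $L^q$, the function $u$ tends to $0$ at infinity. It is positive because it is superharmonic and not zero.

\emph{Step 3: $u$ is radial.}
For a half-space $H$, let $\phi=(u-\bar u)^+\one_H$. Since $(u^\gamma-\bar u^\gamma)^+\one_H\le\gamma P\phi$, Lemma~\ref{lem:G}(iii) shows that \eqref{eq:phi} holds for this $\phi$ too. Thus
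\[
\|\phi\|_q\le C\Big(\int_{\{\phi>0\}}u^q\Big)^{2/n}\|\phi\|_q\,.
\]
So there is $\eta>0$, independent of $H$, such that
\begin{equation}\label{eq:small}
\int_{H\cap\{u>\bar u\}}u^q<\eta\quad\Longrightarrow\quad u\le\bar u\ \text{ in }H\,.
\end{equation}

Fix a unit vector $e$ and let $H_s=\{x\cdot e>s\}$. By \eqref{eq:small}, $u\le\bar u$ in $H_s$ for all large $s$. Let $s_0$ be the infimum of the numbers above which this always holds. It is finite because $u$ is positive and tends to $0$ at infinity.

In $H_{s_0}$, the function $\psi=\bar u-u$ is nonnegative and satisfies $\tr(\bar TA_\psi)=\bar u^{q-1}-u^{q-1}\ge0$, with $\bar T$ built from $\bar u$ and $u$. Locally, $A_u$ ranges in a compact subset of the interior of $\Gamma_k$. By (F1), $\bar T$ is therefore bounded and locally uniformly elliptic. The strong maximum principle \cite[Theorem 9.6]{GT} gives $\psi\equiv0$ or $\psi>0$.

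In the second case, dominated convergence shows that the integral in \eqref{eq:small} for $H_s$ tends to $0$ as $s\to s_0$. This contradicts the definition of $s_0$. So $u$ has a hyperplane of symmetry in every direction.

After a translation, $u$ is symmetric in the coordinate hyperplanes, hence even. A hyperplane of symmetry that missed the origin would, together with its opposite, make $u$ periodic. So $u$ is radial.

\emph{Step 4: conclusion.}
For a radial function, $\rho^{n-1}\sigma_k[u]=\frac1k\binom{n-1}{k-1}\big(\rho^{n-k}(-u')^k\big)'$. Moreover $u'\le0$, since $u$ is superharmonic. Hence
\[
-u'(\rho)=c(n,k)\,\rho\,\Big(\fint_{B_\rho}(u^\gamma)^k\Big)^{1/k}\,.
\]
The function $v=U_{\lambda,0}$ solves the same equation, and we choose $\lambda$ so that $v(0)=u(0)$. By Minkowski's inequality, $|u'-v'|(\rho)\le C\rho\sup_{[0,\rho]}|u-v|$. Gronwall's lemma gives $u=v$.
\end{proof}

The next statement is a one-bubble version of Struwe's compactness theorem \cite{St}.

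\begin{proposition}\label{prop:comp}
Let $u_m\in\A$ satisfy $\|u_m-\G(u_m^\gamma)\|_q\to0$, and suppose that $\int u_m^q$ converges to a limit in $(0,2\mu)$. Then, after applying symmetries, a subsequence converges to $U$ in $L^q$.
\end{proposition}
\begin{proof}
By \eqref{eq:W} with $s=r$, the numbers $[u_m^\gamma]_r$ are bounded away from $0$ for large $m$. After applying symmetries we may assume that $\int_{B_1}u_m^{q-1}\ge c>0$. The $u_m$ are superharmonic and bounded in $L^q$. So a subsequence converges to some $u\in L^q_+$, almost everywhere and in $L^p_{\rm loc}$ for all $p<q$. In particular $u\ne0$.

Put $g_m=|u_m-u|^\gamma$. The Brezis--Lieb lemma \cite{BL83} and its proof give
\[
\int u_m^q=\int u^q+\int|u_m-u|^q+o(1),\qquad\big\||u_m^\gamma-u^\gamma|-g_m\big\|_r\to0\,.
\]
By Lemma~\ref{lem:G}(i),
\begin{equation}\label{eq:BL}
|u_m-\G(u^\gamma)|\le\G g_m+o(1)\,,
\end{equation}
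where the error tends to $0$ in $L^q$.

We claim that $\G g_m\to0$ in $L^1_{\rm loc}$. Fix $L>0$. We have $g_m\one_{B_L}\to0$ in $L^s$ for $k<s<r$, so $W(g_m\one_{B_L})\to0$ in $L^1_{\rm loc}$ by \eqref{eq:W}. On $B_{L/2}$, H\"older's inequality gives $W(g_m\one_{\R^n\setminus B_L})\lesssim L^{-n/q}\|g_m\|_r$. Letting $L\to\infty$ proves the claim.

Thus $u=\G(u^\gamma)$. By \eqref{eq:Gnorm}, $\|u\|_q\le S^{-1/k}\|u\|_q^\gamma$, which means that $\int u^q\ge\mu$. It follows that $\limsup\int|u_m-u|^q<\mu$. On the other hand, \eqref{eq:BL} gives
\[
\|u_m-u\|_q\le S^{-1/k}\|u_m-u\|_q^\gamma+o(1)\,.
\]
Together these force $u_m\to u$ in $L^q$. By Proposition~\ref{prop:liou}, one more symmetry turns $u$ into $U$.
\end{proof}

\begin{corollary}\label{cor:opt}
We have $E(U)=\int U^q=\mu$, so $\delta(U)=0$. If $u_m\in\A$, $\int u_m^q=\mu$ and $\delta(u_m)\to0$, then $\D(u_m,U)\to0$ along a subsequence, after applying symmetries.
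\end{corollary}
\begin{proof}
Such sequences exist by the definition of $S$, and they satisfy $E(u_m)\to S\mu^{(k+1)/q}=\mu$. Choose $f_m\in\C$ with $\|f_m-u_m^\gamma\|_r\to0$. Since $\frac{k+1}r=1+\frac2n$, \eqref{eq:Gnorm} gives $E(\G f_m)\le\mu+o(1)$. Hence
\[
\D(u_m,\G f_m)=E(u_m)-(k+1)\int u_mf_m^k+kE(\G f_m)\le o(1)\,.
\]
By Proposition~\ref{prop:diff}, $\|u_m-\G(u_m^\gamma)\|_q\to0$. Proposition~\ref{prop:comp} now gives $u_m\to U$ in $L^q$, up to symmetries and a subsequence. So $E(U)=\int U^q=\mu$, and
\[
\D(u_m,U)=E(u_m)-(k+1)\int u_mU^{q-1}+k\mu\to0\,.\qedhere
\]
\end{proof}

\section{Controlling the mixed terms}\label{sec:freq}
In this section $v=U$ in \eqref{eq:Tj}. We define
\[
Q_j(\psi,\chi)=\int T_j[\nabla\psi,\nabla\chi],\qquad N(\psi,\chi)=\int U^{q-2}\psi\chi\,,
\]
and abbreviate $Q_j(\psi)=Q_j(\psi,\psi)$ and $N(\psi)=N(\psi,\psi)$. The form $Q_0$ does not depend on $u$. Let $\HH$ be the completion of $C_c^\infty$ with respect to $Q_0$.

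Since $\operatorname{div}(\jx^{-\tau-2}x)\ge(\frac nk-2)\jx^{-\tau-2}$, an integration by parts and Lemma~\ref{lem:bubble} give Hardy's inequality
\[
\int\jx^{-\tau-2}\psi^2\lesssim Q_0(\psi)\,.
\]
As $U^{q-2}\asymp\jx^{-\tau-4}$, Rellich's theorem shows that $\HH$ embeds compactly into $L^2(U^{q-2})$.

A locally Lipschitz function $\psi$ that vanishes at infinity and has $Q_0(\psi)<\infty$ lies in $\HH$. Indeed, it is the limit of $\operatorname{sgn}(\psi)(|\psi|-s)^+$ as $s\downarrow0$. In particular $\HH$ contains $\A-\A$ and
\[
\Z=\operatorname{span}\Big\{U,\ \tfrac nqU+x\cdot\nabla U,\ \partial_1U,\dots,\partial_nU\Big\}\,.
\]
Let $\Pi$ be the $N$-orthogonal projection onto $\Z$.

\begin{lemma}\label{lem:gap}
There is $\theta=\theta(n,k)\in(0,1)$ such that
\[
\gamma N(\psi)\le(1-\theta)Q_0(\psi)+\gamma N(\Pi\psi)\qquad\text{for all }\psi\in\HH\,.
\]
\end{lemma}
\begin{proof}
The problem $Q_0(\psi,\cdot)=\nu N(\psi,\cdot)$ has discrete spectrum and smooth eigenfunctions. The function $U$ is an eigenfunction with $\nu=1$. Differentiating $\sigma_k[U_{\lambda,z}]=U_{\lambda,z}^{q-1}$ in the parameters shows that the other generators of $\Z$ are eigenfunctions with $\nu=\gamma$. It suffices to show that all eigenvalues on the orthogonal complement of $\Z$ exceed $\gamma$.

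For $\zeta\in C_c^\infty$ and small $\eps$ we have $U+\eps\zeta\in\A$. Expanding the inequality $\delta(U+\eps\zeta)\ge0$ to second order gives
\[
Q_0(\zeta)\ge\gamma N(\zeta)-C\,N(U,\zeta)^2\,.
\]
By density, $Q_0\ge\gamma N$ on the orthogonal complement of $U$.

It remains to identify the eigenspace of $\gamma$. By rotation invariance, it is spanned by functions $g(|x|)Y(x/|x|)$ with $Y$ a spherical harmonic, say of degree $\ell$. If $\ell\ge2$, replace $Y$ by a harmonic of degree one with the same norm. This preserves $N$ and strictly decreases $Q_0$, and the new function is orthogonal to $U$. That is impossible.

For $\ell=0$ and $\ell=1$, the function $g$ is smooth on $[0,\infty)$ and solves a Sturm--Liouville equation whose leading coefficient is a multiple of $\rho^{n-1}(1+\rho^2)^{-\tau/2}$. The Wronskian of two such solutions, multiplied by this coefficient, is constant and vanishes at $\rho=0$. So $g$ is unique up to a factor, and $gY\in\Z$.
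\end{proof}

We come to the main step. It is the counterpart of the frequency decomposition in \cite[Section 4]{Gl}.

\begin{lemma}\label{lem:freq}
Let $X\subset C_c^\infty$ be a finite-dimensional space. Let $u=U+\varphi\in\A$ with $I=I(u,U)\le1$, and let $\varphi_1$ be the $Q_0$-orthogonal projection of $\varphi$ onto $X$. Then
\[
I_j\ge Q_0(\varphi_1)-C_XI^{3/2}\qquad\text{for }j=0,\dots,k-1\,.
\]
\end{lemma}
\begin{proof}
We have $Q_0(\varphi_1)\le Q_0(\varphi)=I_0\le I$. The elements of $X$ are supported in a fixed compact set, on which $A_U$ stays in a compact subset of the interior of $\Gamma_k$. As all norms on $X$ are equivalent, there is $L\le C_XI^{1/2}$ such that $LA_U\pm A_{\varphi_1}\in\Gamma_k$ everywhere. By (F1), for $1\le j\le k-1$,
\[
-LT_{j-1}\le T\big(A_{\varphi_1},A_u^{(j-1)},A_U^{(k-1-j)}\big)\le LT_{j-1}\,.
\]

Let $\psi\in\A-\A$. The symmetry of \eqref{eq:mixed} lets us move the second derivatives from $\varphi$ to $\varphi_1$:
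\begin{align*}
Q_j(\psi,\varphi_1)-Q_{j-1}(\psi,\varphi_1)&=E\big(\psi,\varphi_1,\varphi,u^{(j-1)},U^{(k-1-j)}\big)\\
&=\int T\big(A_{\varphi_1},A_u^{(j-1)},A_U^{(k-1-j)}\big)[\nabla\psi,\nabla\varphi]\,.
\end{align*}
Hence
\[
|Q_j(\psi,\varphi_1)-Q_{j-1}(\psi,\varphi_1)|\le L\,Q_{j-1}(\psi)^{1/2}I_{j-1}^{1/2}\le C_XI\,Q_{j-1}(\psi)^{1/2}\,.
\]
Taking $\psi=\varphi$ and summing in $j$, we get
\[
Q_j(\varphi,\varphi_1)\ge Q_0(\varphi,\varphi_1)-C_XI^{3/2}=Q_0(\varphi_1)-C_XI^{3/2}\,.
\]
Taking $\psi=\varphi_1$, we get by induction on $j$ that $Q_j(\varphi_1)\le Q_0(\varphi_1)+C_XI^{3/2}$.

Finally, admissibility gives $Q_j(\varphi-\varphi_1)\ge0$. Therefore
\[
I_j=Q_j(\varphi)\ge2Q_j(\varphi,\varphi_1)-Q_j(\varphi_1)\ge Q_0(\varphi_1)-C_XI^{3/2}\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:coer}
Let $u=U+\varphi\in\A$ with $\Pi\varphi=0$ and $I=I(u,U)\le1$. Then
\[
\gamma N(\varphi)\le(1-\theta)I_j+\omega(I)\,I\qquad\text{for every }j=0,\dots,k-1\,.
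\]
\end{proposition}
\begin{proof}
Fix $\eta\in(0,1)$. There is a finite-dimensional space $X\subset C_c^\infty$ such that $N\le\eta^2Q_0$ on its $Q_0$-orthogonal complement. To see this, take increasing spaces $X_m$ with dense union. Unit vectors $\psi_m\perp X_m$ converge weakly to $0$, so $N(\psi_m)\to0$ by compactness.

Write $\varphi=\varphi_1+\varphi_2$, with $\varphi_1$ as in Lemma~\ref{lem:freq}. Then $N(\varphi_1)\lesssim I$ and $N(\varphi_2)\le\eta^2I$. Since $\Pi\varphi_1=-\Pi\varphi_2$, also $N(\Pi\varphi_1)\le\eta^2I$. Lemmas~\ref{lem:gap} and~\ref{lem:freq} give
\[
\gamma N(\varphi)\le\gamma N(\varphi_1)+C\eta I\le(1-\theta)Q_0(\varphi_1)+C\eta I\le(1-\theta)I_j+(C\eta+C_XI^{1/2})I\,.
\]
Here $C$ depends only on $n$ and $k$, and $\eta$ is arbitrary.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
We first choose the nearest bubble. Let $u\in\A\setminus\{0\}$. By \eqref{eq:D} and Corollary~\ref{cor:opt},
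\begin{equation}\label{eq:Dalpha}
\D(u,\alpha U_{\lambda,z})=E(u)-(k+1)\alpha^k\int uU_{\lambda,z}^{q-1}+k\alpha^{k+1}\mu\,.
\end{equation}
The functions $U_{\lambda,z}^{q-1}$ tend weakly to $0$ in $L^{q'}$ as $(\lambda,z)$ leaves the compact subsets of $(0,\infty)\times\R^n$. So the integral in \eqref{eq:Dalpha} attains a positive maximum $\Lambda$. The minimum of $\D(u,\cdot)$ on $\M$ is therefore attained, with $\alpha=\Lambda/\mu$, and it equals
\begin{equation}\label{eq:d}
d(u)=E(u)-\Lambda^{k+1}\mu^{-k}\,.
\end{equation}
After a symmetry, the minimizer is $\alpha U$. The first order conditions then say that
\begin{equation}\label{eq:dec}
u=\alpha v,\qquad v=U+\varphi\in\A,\qquad\Pi\varphi=0\,.
\end{equation}
If $\D(u_m,U)\to0$, then $d(u_m)\to0$. In that case Proposition~\ref{prop:diff} shows that the corresponding $\alpha_m$ tend to $1$, and hence $I(v_m,U)\to0$.

Next we expand the nonlinear terms. Let $v$ be as in \eqref{eq:dec}, with $I=I(v,U)\le1$. We have $N(\varphi)\lesssim I$. By Proposition~\ref{prop:diff}, $\int|\varphi|^q\lesssim I^{q/(k+1)}=\omega(I)I$. For every $\eta>0$, the pointwise errors in the two expansions below are at most $\eta U^{q-2}\varphi^2+C_\eta|\varphi|^q$. Using also $\int U^{q-1}\varphi=0$, we obtain
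\begin{align}
\int v^q&=\mu+\frac{q(q-1)}2N(\varphi)+\omega(I)I\,,\label{eq:exp1}\\
\int\varphi\,(v^{q-1}-U^{q-1})&=(q-1)N(\varphi)+\omega(I)I\,.\label{eq:exp2}
\end{align}
The same orthogonality gives the exact identity
\begin{equation}\label{eq:exp3}
E(v)=\mu+\D(v,U)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $u=0$ is trivial. H\"older's inequality gives $\Lambda\le\mu^{1/q'}\|u\|_q$. Since $S=\mu^{1-(k+1)/q}$, the upper bound $\delta(u)\le d(u)$ follows from \eqref{eq:d}.

For the lower bound, first let $v$ be as in \eqref{eq:dec}, with $I$ small. By the concavity of $t\mapsto t^{(k+1)/q}$ and \eqref{eq:exp1},
\[
S\|v\|_q^{k+1}\le\mu+\frac{k+1}q\Big(\int v^q-\mu\Big)=\mu+\frac{k(k+1)}2\gamma N(\varphi)+\omega(I)I\,.
\]
Now $\frac{k(k+1)}2=\sum_{j=0}^{k-1}(k-j)$. So \eqref{eq:exp3}, \eqref{eq:ID} and Proposition~\ref{prop:coer} give
\[
\delta(v)\ge\sum_{j=0}^{k-1}(k-j)\big(I_j-\gamma N(\varphi)\big)+\omega(I)I\ge\theta\,\D(v,U)+\omega(I)I\,.
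\]
Since $I\le\D(v,U)=d(v)$, we conclude by homogeneity that
\begin{equation}\label{eq:local}
\delta(u)\ge\frac\theta2\,d(u)\qquad\text{whenever }I(v,U)\text{ is small enough.}
\end{equation}

If the theorem were false, there would be $u_m\in\A$ with $\int u_m^q=\mu$ and $\delta(u_m)<d(u_m)/m$. As $d(u_m)\le E(u_m)=\mu+\delta(u_m)$, this implies $\delta(u_m)\to0$. By Corollary~\ref{cor:opt} we may assume that $\D(u_m,U)\to0$. Then \eqref{eq:local} applies for large $m$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:norms}]
Let $V$ minimize $\D(u,\cdot)$ on $\M$. By Proposition~\ref{prop:diff}, $\|u-V\|_q^{k+1}\lesssim\D(u,V)$. By Lemma~\ref{lem:bubble} and scaling, $T(A_V^{(k-1)})\asymp|\nabla^2V|^{k-1}\mathrm{Id}$. So the weighted integral is comparable to $I_0\le\D(u,V)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
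Put $e=\sigma_k[u]-u^{q-1}$ and $\eps=\|e\|_{q'}$, which we may assume finite. By Proposition~\ref{prop:diff}, it is enough to bound $\D(u,U_{\lambda,z})$.

Suppose first that $\eps\le1$ and that in \eqref{eq:dec} both $I=I(v,U)$ and $|\alpha-1|$ are small. We have
\begin{equation}\label{eq:v}
\sigma_k[v]=\alpha^{q-1-k}v^{q-1}+\alpha^{-k}e\,.
\end{equation}
Multiply by $\varphi$, integrate, and use $\int U^{q-1}\varphi=0$ and \eqref{eq:exp2}. This gives
\[
I=\alpha^{q-1-k}k\gamma N(\varphi)+\omega(I)I+\alpha^{-k}\int\varphi e\,.
\]
Summing Proposition~\ref{prop:coer} over $j$ yields $k\gamma N(\varphi)\le(1-\theta)I+\omega(I)I$. Thus
\[
I\lesssim\eps\|\varphi\|_q\lesssim\eps I^{\frac1{k+1}}\,,
\]
that is, $I\lesssim\eps^{(k+1)/k}$.

Next multiply \eqref{eq:v} by $v$ and integrate. By \eqref{eq:exp1} and \eqref{eq:exp3}, we get $|\alpha-1|\lesssim I+\eps\lesssim\eps$. Therefore
\begin{equation}\label{eq:local2}
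\D(u,U)=\alpha^{k+1}\D(v,U)+\mu\big(\alpha^{k+1}-(k+1)\alpha+k\big)\lesssim I+(\alpha-1)^2\lesssim\eps^{\frac{k+1}k}\,.
\end{equation}

If the theorem were false, there would be $u_m$ satisfying its hypotheses with $\D(u_m,U_{\lambda,z})>m\,\eps_m^{(k+1)/k}$ for all $\lambda$ and $z$. Since
\[
\D(u_m,U)\le E(u_m)+k\mu=\int u_m^q+\int u_me_m+k\mu\lesssim1+\eps_m\,,
\]
we must have $\eps_m\to0$. By \eqref{eq:uG}, $\|u_m-\G(u_m^\gamma)\|_q\to0$. By Proposition~\ref{prop:comp}, we may assume that $u_m\to U$ in $L^q$. Then $\sigma_k[u_m]\to U^{q-1}$ in $L^{q'}$, so $\D(u_m,U)\le kI(u_m,U)\to0$. Hence \eqref{eq:local2} applies for large $m$, after a symmetry, which is a contradiction.
\end{proof}

\section{A question about several bubbles}
An upper bound on $\int u^q$ is needed in Theorem~\ref{thm:crit}. Indeed, $U+U(\cdot-y)$ almost solves the equation for large $|y|$, and it stays far from $\M$.

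\begin{question}
Suppose that $u\in\A$ is close in $L^q$ to a sum of $\ell\ge2$ weakly interacting bubbles. What is the optimal bound for its distance from such sums in terms of $\|\sigma_k[u]-u^{q-1}\|_{q'}$?
\end{question}

For $k=1$ the answer depends on the dimension \cite{FG,DSW}. For $k\ge2$, Proposition~\ref{prop:diff} still applies, because sums of bubbles are admissible. What we lack is a version of Lemma~\ref{lem:freq} that is uniform in the configuration, together with sharp estimates of the interaction between the bubbles.

\appendix
\section{Optimality of the exponents}\label{app}
\begin{proposition}
In Corollary~\ref{cor:norms}, restricted to $\|u\|_q\asymp1$, neither term on the right can be replaced by a power of itself with exponent less than one. In Theorem~\ref{thm:crit}, the exponent $\frac{k+1}k$ cannot be increased.
\end{proposition}
\begin{proof}
Fix a small $\eps>0$ and let $u=U+\eps U(\cdot-y)\in\A$. By Lemma~\ref{lem:bubble}, $\nabla^2U\in L^r$. So the mixed terms in $\sigma_k[u]$ tend to $0$ in $L^{r/k}=L^{q'}$ as $|y|\to\infty$. It follows that
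\[
E(u)\to(1+\eps^{k+1})\mu,\qquad\int u^q\to(1+\eps^q)\mu,\qquad\|\sigma_k[u]-u^{q-1}\|_{q'}\to(\eps^k-\eps^{q-1})\mu^{1/q'}\,.
\]
Thus $\delta(u)\lesssim\eps^{k+1}$ and $\|\sigma_k[u]-u^{q-1}\|_{q'}\lesssim\eps^k$ for large $|y|$.

Every $V\in\M$ has convex superlevel sets, so $V(x+y/2)\ge\min\{V(x),V(x+y)\}$. For $x\in B_1$ we have $u(x)\gtrsim\eps$ and $u(x+y)\gtrsim\eps$, while $u(x+y/2)\to0$ uniformly as $|y|\to\infty$. So for large $|y|$ we have $|u-V|\gtrsim\eps$ at one of these three points. Hence $\|u-V\|_q\gtrsim\eps$ for every $V\in\M$. This proves the claims about the $L^q$ term and about Theorem~\ref{thm:crit}.

For the gradient term, let $u=U+\eps\zeta$ with $\zeta\in C_c^\infty(B_1)$ not zero. Then $\delta(u)\le\D(u,U)\le C\eps^2$. Any $V=\alpha U_{\lambda,z}$ satisfying the modified inequality tends to $U$ in $L^q$ as $\eps\to0$, so $(\alpha,\lambda,z)\to(1,1,0)$.

The nonzero elements of $\Z$ are real analytic and nonconstant. Therefore $(\alpha,\lambda,z)\mapsto\nabla V\in L^2(B_1)$ is an immersion near $(1,1,0)$, and $\nabla\zeta$ is not tangent to it. Hence
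\[
\int_{B_1}|\nabla^2V|^{k-1}|\nabla(u-V)|^2\ge c\eps^2\,,
\]
which rules out any smaller power.
\end{proof}

\end{document}
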